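\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\rr}{\varrho}
\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dy}{\,\mathrm{d}y}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\data}{\textnormal{\texttt{data}}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator*{\osc}{osc}

\title[The optimal gap for parabolic $(p,q)$-equations]{The optimal gap for gradient bounds in irregular parabolic equations with $(p,q)$-growth}
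\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35K20, 35K92, 35B65, 35B44}
\keywords{Parabolic equations, $(p,q)$-growth, Schauder theory, gradient blow-up}

\begin{document}

\begin{abstract}
We find the exact range of exponents in which bounded solutions to parabolic equations with $(p,q)$-growth and Sobolev coefficients have locally bounded gradient. For coefficients that are $\alpha$-H\"older continuous in space, the same method gives H\"older continuity of the gradient when $q<p+\alpha$, while the gradient may blow up when $q>p+\alpha$.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

This paper concerns scalar solutions to the Cauchy-Dirichlet problem
\begin{equation}\label{pdd}
\begin{cases}
\ \partial_t u-\diver a(x,t,Du)=0&\text{in }\Omega_T\\
\ u=f&\text{on }\partial_{par}\Omega_T.
\end{cases}
\end{equation}
The field $a(\cdot)$ has $(p,q)$-growth in the sense of \eqref{ref} and is only measurable in time. With $H(z):=\mu^2+|z|^2$, its dependence on $x$ is controlled by
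\begin{equation}\label{coef}
|a(x_1,t,z)-a(x_2,t,z)|\le|x_1-x_2|^{\alpha}\big[\gamma(x_1,t)+\gamma(x_2,t)\big]\Big[H(z)^{\frac{p-1}2}+H(z)^{\frac{q-1}2}\Big],
\end{equation}
where $\alpha\in(0,1]$ and $\gamma\in L^d(\Omega_T)$. H\"older coefficients correspond to $d=\infty$. The case $\alpha=1$ covers Sobolev coefficients, that is
\begin{equation}\label{sob}
|\partial_xa(x,t,z)|\le\gamma(x,t)\Big[H(z)^{\frac{p-1}2}+H(z)^{\frac{q-1}2}\Big].
\end{equation}
Under \eqref{sob}, De Filippis \cite[Theorem 1]{df} constructed a solution of \eqref{pdd} with locally bounded gradient, provided that
\begin{equation}\label{old}
q<p+\frac2{n+2}-\frac pd,\qquad d>\max\Big\{\frac p2,1\Big\}(n+2),\qquad p>\frac{2nd}{(n+2)(d-2)}.
\end{equation}
We show that for bounded solutions, and for every $p>1$, the correct condition is
\begin{equation}\label{gap}
\alpha d>n+2\qquad\text{and}\qquad q\le p+\alpha-\frac{n+p}d,\qquad\text{with $q<p+\alpha$ if $d=\infty$.}
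\end{equation}
To state the results, we set
\begin{equation}\label{exps}
\Gamma:=p+\alpha-\frac{n+p}d-q,\qquad\alpha_0:=\alpha-\frac{n+2}d,\qquad\kappa:=\max\Big\{\frac2{p+1-q},\frac4p\Big\}.
\end{equation}

\begin{theorem}\label{t1}
Assume \eqref{ref}, \eqref{coef} and \eqref{gap}, and let $u\in L^q_\loc(0,T;W^{1,q}_\loc(\Omega))$ be a locally bounded weak solution of $\eqref{pdd}_1$. Then $Du\in L^\infty_\loc(\Omega_T,\R^n)$. If $d=\infty$, then $Du$ is locally H\"older continuous.

If $d<\infty$ and $\Gamma>0$, then for every $Q_\rr\Subset\Omega_T$ with $\rr\le1$ we have
\begin{equation}\label{est}
\|Du\|_{L^\infty(Q_{\rr/2})}\le c\Big(\frac M\rr\Big)^{\kappa}+c\big(M^{\alpha_0}\|\gamma\|_{L^d(Q_\rr)}\big)^{1/\Gamma},
\end{equation}
where $M:=\rr+\osc_{Q_\rr}u$ and $c\equiv c(\data)$. If $\Gamma=0$, estimate \eqref{est} holds without its last term as soon as $M^{\alpha_0}\|\gamma\|_{L^d(Q_\rr)}\le1/c$.
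\end{theorem}

\begin{theorem}\label{t2}
Assume \eqref{ref}, \eqref{coef}, \eqref{gap} and \eqref{ggg}. Suppose that either $f$ is bounded, or
\begin{equation}\label{unb}
p>\frac{2n}{n+2}\qquad\text{and}\qquad q<p+\max\Big\{\frac2{n+2},\frac{2(p-1)}n\Big\}.
\end{equation}
Then \eqref{pdd} has a weak solution $u$ that is locally Lipschitz continuous in space and locally $\frac12$-H\"older continuous in time. In particular, Theorem \ref{t1} applies to $u$. Moreover:
\begin{itemize}
\item[(i)] if $\alpha=1$, then $V_{\mu,p}(Du)\in L^2_\loc(0,T;W^{1,2}_\loc(\Omega,\R^n))$;
\item[(ii)] if $\Gamma>0$, $p>\frac{2n}{n+2}$ and $q<p+\frac2{n+2}$, then for every $Q_\rr\Subset\Omega_T$ with $\rr\le1$
\begin{equation}\label{est2}
\|Du\|_{L^\infty(Q_{\rr/2})}\le\frac c{\rr^{\beta}}\Big(1+\int_{Q_\rr}|Du|^p\dy\Big)^{\beta},
\end{equation}
with $c\equiv c(\data,\|\gamma\|_{L^d(\Omega_T)})$ and $\beta\equiv\beta(n,p,q,\alpha,d)$.
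\end{itemize}
\end{theorem}

\begin{theorem}\label{t3}
Let $n\ge2$, $1<p\le q$, $\alpha\in(0,1]$ and $d\in[1,\infty]$, and suppose that $\alpha d\le n+2$ or $\Gamma<0$. Then, on a cylinder $\Omega_T$ over a ball:
\begin{itemize}
\item[(i)] there is a field satisfying \eqref{ref} and \eqref{coef} for which $\eqref{pdd}_1$ has a bounded weak solution $u\in L^q(0,T;W^{1,q}(\Omega))$ with $Du\notin L^\infty_\loc(\Omega_T,\R^n)$;
\item[(ii)] there are a field satisfying \eqref{ref} and \eqref{coef} and a bounded Lipschitz datum $f$ for which no weak solution of \eqref{pdd} has locally bounded gradient.
\end{itemize}
The fields are smooth in $x$ for every $t$, and they satisfy \eqref{sob} when $\alpha=1$.
\end{theorem}

The notation is explained in Sections \ref{not}--\ref{ma}. For $d<\infty$, condition \eqref{gap} is therefore necessary and sufficient, borderline cases included. Since \eqref{old} implies \eqref{unb} and the hypotheses of Theorem \ref{t2} (ii) with $\alpha=1$, Theorem \ref{t2} contains the main result of \cite{df}. The bound on $q$ in \eqref{gap} exceeds the one in \eqref{old} by $n(\frac1{n+2}-\frac1d)$. When $p\ge1+n/2$, condition \eqref{unb} follows from \eqref{gap}, so the range is optimal for the whole class of data considered in \cite{df}.

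The main example is the double phase equation
\begin{equation}\label{dp}
\partial_tu-\diver\big(|Du|^{p-2}Du+b(x,t)|Du|^{q-2}Du\big)=0,\qquad0\le b\in L^\infty(\Omega_T).
\end{equation}
When $\Gamma<0$, the counterexample in Theorem \ref{t3} (i) has exactly this form. The results also identify the threshold for Sobolev coefficients under standard growth $p=q$. It is $d>n+2$ for $p\le2$, and $d\ge n+p$ for $p>2$.

We leave two questions open. One is the endpoint $d=\infty$, $q=p+\alpha$. The other is the optimal form of \eqref{unb}, which we use only to bound $u$ when $f$ is unbounded. Our proof relies on truncations and does not cover systems.

We now compare these results with earlier work. The elliptic theory goes back to Marcellini \cite{ma}. For the double phase functional, gradient regularity holds if $q\le p+\alpha p/n$, and for bounded minimizers if $q\le p+\alpha$ \cite{bcm,cm}; see \cite{elm} for counterexamples. Schauder theory for general nonuniformly elliptic problems is due to De Filippis and Mingione \cite{dm1,dm2}. Bounded minimizers of functionals with Sobolev coefficients are treated by Eleuteri and Passarelli di Napoli \cite{ep}.

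In the parabolic case, B\"ogelein, Duzaar and Marcellini \cite{bdm} proved gradient bounds for $2\le p\le q<p+4/n$, and Singer \cite{si} dealt with $p<2$. They use Lipschitz coefficients and stronger structure conditions than ours. For \eqref{dp} with $p\ge2$ and $b$ H\"older continuous in space and time, the gradient is higher integrable if $q\le p+2\alpha/(n+2)$ \cite{kkm}. For bounded solutions and $q\le p+\alpha$, both H\"older continuity of $u$ \cite{kms} and higher integrability of $Du$ \cite{cgk,ko} are known. Sen and Siltakoski \cite{ss} obtained Lipschitz bounds for \eqref{dp} with $q\le p+1$ by viscosity methods, assuming that $b$ is Lipschitz in space and has some regularity in time. Oh \cite{oh} showed that no gap bound is needed when $b=b(t)$, and noted that none of the parabolic gap bounds was known to be sharp. Parabolic Schauder estimates are available under standard and Orlicz growth \cite{an,st}. We know of no earlier ones under $(p,q)$-growth. By Theorem \ref{t3}, for time-measurable coefficients the threshold is $p+\alpha$ even when $p>n$, so it is then smaller than the elliptic one.

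The proof does not differentiate the equation and does not freeze the coefficients. It rests on the identity $\tau_{2h}u(x)=\tau_hu(x)+\tau_hu(x+h)$ for finite differences. If $k\ge\frac12\sup\tau_{2h}u$, then $(\tau_hu-k)_+$ cannot be positive at both $x$ and $x+h$, so it satisfies a Poincar\'e inequality at scale $|h|$. A De Giorgi iteration then bounds the difference quotient of step $h$ by that of step $2h$, with errors that are summable over dyadic scales.

The identity is the one behind Marchaud's inequality. Finite differences were combined with the maximum principle in linear Schauder theory by Brandt \cite{br}, and our argument can be seen as an integral version of the Ishii--Lions method \cite{il}. We also use DiBenedetto's intrinsic scaling \cite{d}, the reabsorption of an a priori gradient bound as in \cite{dm1}, and approximations of the kind used in \cite{bdm,df}.

\subsubsection*{Organization of the paper}
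Section \ref{pre} collects assumptions and tools. The a priori estimate is proved in Section \ref{apr}. Theorems \ref{t1} and \ref{t2} are proved in Section \ref{grad}, and Theorem \ref{t3} in Section \ref{cex}.

\section{Preliminaries}\label{pre}

\subsection{Notation}\label{not}
The set $\Omega\subset\R^n$, $n\ge2$, is open and bounded, and $\Omega_T:=\Omega\times(0,T)$. We write $y=(x,t)$ and $Q_\rr(x_0,t_0):=B_\rr(x_0)\times(t_0-\rr^2,t_0)$. Suprema and oscillations are essential ones. We put $\tau_hw(x,t):=w(x+h,t)-w(x,t)$ and
\[
V_{\mu,p}(z):=H(z)^{\frac{p-2}4}z,\qquad P:=\max\{p,2\},\qquad p_*:=\frac{p(n+2)}n,\qquad r:=p'(q-1).
\]
Constants $c\ge1$ may change from line to line. In Sections \ref{apr}, \ref{app} and \ref{linf} they depend only on $\data:=(n,\nu,L,p,q,\alpha,d)$. Testing with functions of the solution is justified by Steklov averages, see \cite[Chapter II]{d}.

\subsection{Main assumptions}\label{ma}
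Let $1<p\le q$, $\mu\in[0,1]$ and $0<\nu\le L$. The field $a\colon\Omega_T\times\R^n\to\R^n$ is measurable in $(x,t)$, continuous in $z$, and $C^1$ in $z\ne0$. It satisfies
\begin{equation}\label{ref}
\begin{cases}
\ |a(x,t,z)|+H(z)^{\frac12}|\partial_za(x,t,z)|\le L\big[H(z)^{\frac{p-1}2}+H(z)^{\frac{q-1}2}\big]\\
\ \partial_za(x,t,z)\xi\cdot\xi\ge\nu H(z)^{\frac{p-2}2}|\xi|^2.
\end{cases}
\end{equation}
We require \eqref{coef} for a.e.\ $t$, all $z$, and all $x_1,x_2$ lying in a common ball contained in $\Omega$. The function $\gamma$ takes values in $[0,\infty]$, and is a constant if $d=\infty$. The datum satisfies
\begin{equation}\label{ggg}
f\in C_\loc(\R;L^2_\loc(\R^n))\cap L^r_\loc(\R;W^{1,r}_\loc(\R^n)),\qquad\partial_tf\in L^{p'}_\loc(\R;W^{-1,p'}_\loc(\R^n)).
\end{equation}

\begin{definition}
A function $u\in L^p_\loc(0,T;W^{1,p}_\loc(\Omega))$ is a weak solution of $\eqref{pdd}_1$ if $a(\cdot,Du)\in L^1_\loc$ and the equation holds in the sense of distributions. It is a weak solution of \eqref{pdd} if, in addition, $u-f\in L^p(0,T;W^{1,p}_0(\Omega))$ and
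\[
\lim_{\delta\to0}\frac1\delta\int_0^\delta\int_\Omega|u(x,t)-f(x,0)|^2\dx\dd t=0.
\]
\end{definition}

\begin{remark}
If $d>1$, then \eqref{sob} implies \eqref{coef} with $\alpha=1$ and with $\gamma$ replaced by $c(n)$ times its maximal function in the space variable. This is the pointwise characterization of Sobolev functions \cite{ha}. The maximal function again belongs to $L^d(\Omega_T)$.
\end{remark}

Most of the paper uses only the following standard consequences of \eqref{ref} and \eqref{coef}, in which $c_0\equiv c_0(\data)$:
\begin{equation}\label{str}
\begin{cases}
\ |a(x,t,z)|\le c_0(1+|z|)^{q-1}\\
\ [a(x,t,z_1)-a(x,t,z_2)]\cdot(z_1-z_2)\ge c_0^{-1}(1+|z_1|+|z_2|)^{p-P}|z_1-z_2|^P\\
\ |a(x_1,t,z)-a(x_2,t,z)|\le c_0|x_1-x_2|^\alpha[\gamma(x_1,t)+\gamma(x_2,t)](1+|z|)^{q-1}.
\end{cases}
\end{equation}

\subsection{Auxiliary results}
For $s,m\ge1$ and functions $w$ vanishing on the lateral boundary of a cylinder, we have the embedding \cite[Chapter I, Proposition 3.1]{d}
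\begin{equation}\label{emb}
\int|w|^{\frac{s(n+m)}n}\dy\le c(n,s,m)\Big(\sup_t\int|w|^m\dx\Big)^{\frac sn}\int|Dw|^s\dy.
\end{equation}
On $Q_\rr$, it holds without boundary conditions if $|Dw|^s$ is replaced by $|Dw|^s+\rr^{-s}|w|^s$. We also need two classical iteration lemmas.

\begin{lemma}\label{iter}
Let $A,B\ge0$ and $s,\eps>0$.
\begin{itemize}
\item[(i)] If $Z\ge0$ is bounded and $Z(\tau_1)\le\frac12Z(\tau_2)+A(\tau_2-\tau_1)^{-s}+B$ for $\rr/2\le\tau_1<\tau_2\le\rr$, then $Z(\rr/2)\le c(s)(A\rr^{-s}+B)$.
\item[(ii)] If $Z\ge0$ is non-increasing and $(l-k)^sZ(l)\le AZ(k)^{1+\eps}$ for $l>k\ge k_0$, then $Z(k)=0$ for $k>k_0+c(s,\eps)(AZ(k_0)^\eps)^{1/s}$.
\end{itemize}
\end{lemma}

The next statement is the power case of \cite[Theorem 1.1]{an}; see also \cite{st}. We use it only qualitatively.

\begin{lemma}\label{std}
Assume \eqref{ref} with $p=q>1$, and suppose that
\[
|a(x_1,t,z)-a(x_2,t,z)|\le L|x_1-x_2|^\alpha(1+|z|)^{p-1}.
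\]
Then every locally bounded weak solution of $\eqref{pdd}_1$ has locally H\"older continuous gradient.
\end{lemma}

In the last lemma, the zero order term makes the constant independent of the size of the support.

\begin{lemma}\label{dg}
Let $I$ be a bounded interval, and let $\phi\ge0$ be a bounded function on $\R^n\times I$ with bounded support and $D\phi\in L^P$. Put $\phi_k:=(\phi-k)_+$ and $A_k:=\{\phi>k\}$. Let $0\le F_i\in L^{m_i}$, where $n+P<m_1\le m_2<\infty$, and assume that for all $k>0$
\begin{equation}\label{dg1}
\sup_{t\in I}\int\phi_k^P\dx+\int\big(|D\phi_k|^P+\phi_k^P\big)\dy\le\int_{A_k}\big(F_1^P+F_2^P\big)\dy.
\end{equation}
Then $\sup\phi\le c(n,P,m_1,m_2)\big(\|F_1\|_{L^{m_1}}+\|F_2\|_{L^{m_2}}\big)$.
\end{lemma}

\begin{proof}
By homogeneity we may assume $\|F_1\|_{L^{m_1}}+\|F_2\|_{L^{m_2}}=1$. The right-hand side of \eqref{dg1} is then at most $|A_k|^{1-P/m_1}+|A_k|^{1-P/m_2}$. Hence
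\[
k^P|A_{2k}|\le2(1+|A_k|)^{1-P/m_2}.
\]
Multiplying by $2^{m_2}k^{m_2-P}$, we see that the finite number $S:=\sup_{0<k\le1}k^{m_2}(1+|A_k|)$ satisfies $S\le1+2^{m_2+1}S^{1-P/m_2}$. Thus $|A_1|\le S\le c$. For $k\ge1$, the right-hand side of \eqref{dg1} is therefore at most $c|A_k|^{1-P/m_1}$. Now \eqref{emb} with $s=m=P$ gives
\[
(l-k)^{\frac{P(n+P)}n}|A_l|\le c|A_k|^{(1-\frac P{m_1})(1+\frac Pn)}\qquad\text{for }l>k\ge1.
\]
The last exponent exceeds one because $m_1>n+P$. Lemma \ref{iter} (ii) concludes the proof.
\end{proof}

\section{A priori estimates for Lipschitz solutions}\label{apr}

\begin{proposition}\label{p1}
Assume \eqref{gap} with $d<\infty$, and let $a(\cdot)$ be a Carath\'eodory field satisfying \eqref{str} in $Q_\rr$, $\rr\le1$. Let $u$ be a bounded weak solution of $\eqref{pdd}_1$ in $Q_\rr$ with $Du\in L^\infty_\loc(Q_\rr,\R^n)$, and let $M\ge\rr+\osc_{Q_\rr}u$. If $\Gamma>0$, then \eqref{est} holds. If $\Gamma=0$, it holds without its last term, provided that $M^{\alpha_0}\|\gamma\|_{L^d(Q_\rr)}\le1/c$.
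\end{proposition}

The proof takes five steps.

\subsubsection*{Step 1: Reduction to a halving property}
We may work in $Q_{\rr-\eps}(x_0,t_0-\eps^2)$ and let $\eps\to0$ at the end. So we assume $Du\in L^\infty(Q_\rr,\R^n)$, and also $(x_0,t_0)=(0,0)$. Fix $\rr/2\le\tau_1<\tau_2\le\rr$ and put $\delta:=\tau_2-\tau_1$. We shall find $c_*\equiv c_*(\data)\ge16$ such that the conditions
\begin{equation}\label{lam}
\lambda\ge\|Du\|_{L^\infty(Q_{\tau_2})},\qquad\lambda\ge\Big(\frac{c_*M}\delta\Big)^\kappa,\qquad\lambda^\Gamma\ge c_*M^{\alpha_0}\|\gamma\|_{L^d(Q_\rr)}
\end{equation}
imply
\begin{equation}\label{half}
\|Du\|_{L^\infty(Q_{\tau_1})}\le\lambda/2.
\end{equation}
The proposition then follows from Lemma \ref{iter} (i), by choosing
\[
\lambda=\|Du\|_{L^\infty(Q_{\tau_2})}+(c_*M/\delta)^\kappa+\big(c_*M^{\alpha_0}\|\gamma\|_{L^d(Q_\rr)}\big)^{1/\Gamma}.
\]
If $\Gamma=0$ we omit the last summand, since $\eqref{lam}_3$ is then the smallness assumption.

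Assume \eqref{lam}, and note that $\lambda\ge1$. Let $\varsigma:=\max\{q-p,1-p/2\}\in[0,1)$, so that $\kappa=2/(1-\varsigma)$. For integers $j\ge0$ define
\begin{equation}\label{theta}
h_j:=\frac{2^{2-j}M}\lambda,\qquad\theta_j:=\frac{\lambda^\varsigma h_j}\delta\le\frac{2^{2-j}}{c_*\lambda^{1/\kappa}}\le\frac14,
\end{equation}
where we used $\eqref{lam}_2$. In particular $h_j\le\delta/4$. We localize by means of
\[
\psi(x,t):=\frac2\delta(|x|-\tau_1)_++\frac4{\delta^2}(-t-\tau_1^2)_+,\qquad t<0.
\]
This function vanishes on $Q_{\tau_1}$ and is at least one outside $Q':=Q_{\tau_1+\delta/2}$. Fix a unit vector $e$, and on $\mathcal Q:=B_{\tau_2-\delta/4}\times(-\tau_2^2,0)$ set
\[
w_j(x,t):=\frac{u(x+h_je,t)-u(x,t)}{\lambda h_j},\qquad\ell_j:=\sup_{\mathcal Q}(w_j-\psi)_+.
\]
We have $|w_j|\le1$ by $\eqref{lam}_1$, and $\ell_0\le1/4$ by the choice of $h_0$.

\subsubsection*{Step 2: A Poincar\'e inequality at scale $h_j$}
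Fix $j\ge1$, write $h:=h_j$, and let
\[
\phi:=\big(w_j-\psi-\ell_{j-1}-h/\delta\big)_+.
\]
Then $0\le\phi\le1$ and $\phi=0$ in $\mathcal Q\setminus Q'$. We extend $\phi$ by zero to $\R^n\times(-\tau_2^2,0)$. Clearly
\begin{equation}\label{rec}
\ell_j\le\ell_{j-1}+\theta_j+\sup\phi.
\end{equation}
Suppose that $\phi$ is positive at both $(x,t)$ and $(x+he,t)$. Since $\psi(x+he,t)\ge\psi(x,t)-2h/\delta$, we get
\[
w_{j-1}(x,t)=\tfrac12\big[w_j(x,t)+w_j(x+he,t)\big]>\psi(x,t)+\ell_{j-1}.
\]
By the definition of $\ell_{j-1}$, this happens only on a null set. Hence, for every $k>0$, the function $\phi_k:=(\phi-k)_+$ satisfies $\phi_k\le|\tau_{he}\phi_k|$ a.e., and so
\begin{equation}\label{poi}
\int\phi_k^P\dy\le h^P\int|D\phi_k|^P\dy.
\end{equation}

\subsubsection*{Step 3: Caccioppoli inequality}
In this step and the next, derivatives and integrals refer to the variables $(\hat x,\hat t)$ given by $x=h\hat x$ and $t=\lambda^{2-p}h^2\hat t$. The factor $h^P$ in \eqref{poi} then disappears. The function $v:=u/(\lambda h)$ satisfies $|Dv|\le1$ and solves the equation with the field
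\[
\hat a(\hat x,\hat t,z):=\lambda^{1-p}a(x,t,\lambda z).
\]
Since $w_j=\tau_ev$, we have $\partial_tw_j=\diver B$, where $B:=\tau_e[\hat a(\cdot,Dv)]$. Put
\[
G:=\lambda^{q-p}h^\alpha\big[\gamma(x,t)+\gamma(x+he,t)\big]\mathbf 1_{Q'}(x,t).
\]
On the rescaled copy $\hat Q'$ of $Q'$, \eqref{str} and Young's inequality give
\[
|B|\le c\lambda^{q-p},\qquad B\cdot Dw_j\ge c^{-1}|Dw_j|^P-cG|Dw_j|\ge c^{-1}|Dw_j|^P-cG^{P'}.
\]
By the definition of $\varsigma$, we also have
\[
|D\psi|\le\lambda^{q-p}|D\psi|\le2\theta_j,\qquad|\partial_t\psi|\le4\lambda^{2-p}h^2/\delta^2\le4\theta_j^2.
\]
We test with $\phi_k$, which vanishes near the parabolic boundary of the rescaled $\mathcal Q$. With $A_k:=\{\phi>k\}$, for a.e.\ time $s$ we obtain
\[
\frac12\int\phi_k^2(\cdot,s)\dx+\int_{A_k\cap\{\hat t<s\}}B\cdot Dw_j\dy=\int_{A_k\cap\{\hat t<s\}}\big(B\cdot D\psi-\phi_k\partial_t\psi\big)\dy\le c\theta_j|A_k|.
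\]
On $A_k$ we have $|D\phi_k|^P\le c|Dw_j|^P+c\theta_j$ and $\phi_k^P\le\phi_k^2$. Together with \eqref{poi}, this yields
\begin{equation}\label{cacc}
\sup_{\hat t}\int\phi_k^P\dx+\int\big(|D\phi_k|^P+\phi_k^P\big)\dy\le c\int_{A_k}\big(G^{P'}+\theta_j\big)\dy.
\end{equation}

\subsubsection*{Step 4: The error at one scale}
By \eqref{cacc}, we can apply Lemma \ref{dg} with
\[
F_1:=cG^{1/(P-1)},\qquad F_2:=c\theta_j^{1/P}\mathbf 1_{\hat Q'}.
\]
We take $m_1:=d(P-1)$, which is admissible because $d>n+2$ and $(n+2)(P-1)\ge n+P$. We take $m_2:=\max\{m_1,2P(n+2),\kappa P(n+p)\}$.

The change of variables multiplies measures by $h^{-n-2}\lambda^{p-2}$. Hence, by \eqref{exps} and $\eqref{lam}_3$,
\[
\|F_1\|_{L^{m_1}}^{P-1}\le ch^{\alpha_0}\lambda^{q-p+\frac{p-2}d}\|\gamma\|_{L^d(Q_\rr)}\le c2^{-j\alpha_0}\lambda^{-\Gamma}M^{\alpha_0}\|\gamma\|_{L^d(Q_\rr)}\le\frac{c2^{-j\alpha_0}}{c_*},
\]
where the norm of $\gamma$ is taken in the original variables. Since $\rr\le M$, we also have
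\[
|\hat Q'|\le c(\rr/h)^{n+2}\lambda^{p-2}\le c2^{j(n+2)}\lambda^{n+p}.
\]
The choice of $m_2$ and \eqref{theta} then give $\|F_2\|_{L^{m_2}}^P\le c\theta_j2^{j/2}\lambda^{1/\kappa}\le c2^{-j/2}/c_*$. Therefore
\begin{equation}\label{err}
\sup\phi\le c\big(2^{-j\alpha_0}/c_*\big)^{\frac1{P-1}}+c\big(2^{-j/2}/c_*\big)^{\frac1P},
\end{equation}
with $c$ independent of $j$, $e$ and $c_*$.

\subsubsection*{Step 5: Summation over the scales}
Since $\alpha_0>0$, estimates \eqref{theta}, \eqref{rec} and \eqref{err} give $\ell_j\le\frac14+cc_*^{-1/P}$ for all $j$. We fix $c_*$ so that this is at most $\frac12$. As $\psi=0$ on $Q_{\tau_1}$, we have $w_j\le\frac12$ there. Letting $j\to\infty$, we get $Du\cdot e\le\lambda/2$ a.e.\ in $Q_{\tau_1}$. Taking $e$ in a countable dense set of directions proves \eqref{half}, and with it Proposition \ref{p1}.\qed

\section{Gradient bounds}\label{grad}

If \eqref{gap} holds with $d=\infty$, then it holds with $\Gamma>0$ for all large finite $d$. We may thus assume $d<\infty$, except when proving H\"older continuity of the gradient. Note also that \eqref{gap} implies $q<p+1$.

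\subsection{Approximating fields}\label{app}
For $x\notin\Omega$, set $a(x,t,z):=H(z)^{(p-2)/2}z$ and $\gamma(x,t):=0$. Let $\tilde a_j$ be obtained by mollifying $a$ in $x$ and in $z$ at scale $1/j$, and let $\gamma_j$ be the mollification of $\gamma$ in $x$. Given $\eps_j\in(0,1]$, define
\[
a_j(x,t,z):=\tilde a_j(x,t,z)+\eps_j(1+|z|^2)^{\frac{q-2}2}z.
\]
The fields $\tilde a_j$ and $a_j$ satisfy $\eqref{str}_{1,2}$ with constants independent of $j$. On each $Q_\rr\Subset\Omega_T$ and for large $j$, they also satisfy $\eqref{str}_3$ with $\gamma_j$ in place of $\gamma$, and $\gamma_j\to\gamma$ in $L^d$. By $\eqref{str}_3$ and continuity in $z$,
\begin{equation}\label{conv}
\tilde a_j(x,t,\cdot)\to a(x,t,\cdot)\quad\text{locally uniformly, for a.e. }(x,t)\in\Omega_T.
\end{equation}
Finally, $a_j$ satisfies the assumptions of Lemma \ref{std} with exponent $q$, with $\mu=1$, and with constants depending on $j$. Hence locally bounded solutions $v\in L^q(W^{1,q})$ of $\partial_tv=\diver a_j(x,t,Dv)$ have locally bounded gradient, and Proposition \ref{p1} applies to them.

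\subsection{Uniform bounds for solutions}\label{linf}

\begin{lemma}\label{bdd}
Let $a(\cdot)$ satisfy $\eqref{str}_{1,2}$ with $q<p+1$, and put $s_*:=\min\{r,p/(p+1-q)\}$. Then
\begin{equation}\label{coer}
a(x,t,z)\cdot(z-\xi)\ge c^{-1}|z|^p-c(1+|\xi|)^{s_*}\qquad\text{for all }z,\xi\in\R^n.
\end{equation}
Moreover, let $v\in C(L^2)\cap L^q(W^{1,q})$ solve $\eqref{pdd}_1$ in a bounded cylinder $\mathcal C$.
\begin{itemize}
\item[(i)] If $k_1\le v\le k_2$ on $\partial_{par}\mathcal C$, then $k_1-c|\mathcal C|^{\frac1{n+2}}\le v\le k_2+c|\mathcal C|^{\frac1{n+2}}$ in $\mathcal C$.
\item[(ii)] If \eqref{unb} holds, then for all $Q_\rr\Subset\mathcal C$ with $\rr\le1$
\[
\sup_{Q_{\rr/2}}|v|\le c\rr^{-\beta}\big(1+\|v\|_{L^{p_*}(Q_\rr)}\big)^\beta,\qquad\beta\equiv\beta(n,p,q).
\]
\end{itemize}
\end{lemma}

\begin{proof}
We omit $(x,t)$. By $\eqref{str}_{1,2}$ we have $a(z)\cdot z\ge c^{-1}|z|^p-c$. Young's inequality applied to $|a(z)||\xi|$ gives \eqref{coer} with the exponent $p/(p+1-q)$. By monotonicity,
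\[
2a(z)\cdot(z-\xi)\ge a(z)\cdot z+a(2\xi)\cdot(z-2\xi),
\]
and Young's inequality now gives \eqref{coer} with the exponent $r\ge q$.

In (i) and (ii) it suffices, by symmetry, to bound $v$ from above.

(i) For $k\ge k_2$, testing with $(v-k)_+$ gives
\[
\sup_t\int(v-k)_+^2\dx+\int|D(v-k)_+|^p\dy\le c|\{v>k\}|.
\]
By \eqref{emb}, $(l-k)^{p_*}|\{v>l\}|\le c|\{v>k\}|^{1+p/n}$ for $l>k$. Apply Lemma \ref{iter} (ii).

(ii) Put $s:=\max\{2,s_*\}\ge p$. Condition \eqref{unb} says exactly that $s<p_*$. For $k\ge1$ and $i\ge0$, let
\[
k_i:=k(1-2^{-i}),\qquad Q^i:=Q_{\rr(1+2^{-i})/2},\qquad Y_i:=\int_{Q^i}(v-k_i)_+^s\dy.
\]
Let $w:=(v-k_{i+1})_+$, and let $\eta$ be a standard parabolic cut-off between $Q^{i+1}$ and $Q^i$. Note that $|Q^i\cap\{w>0\}|\le2^{(i+1)s}k^{-s}Y_i$. We test with $\eta^sw$ and use \eqref{coer} with $\xi=-swD\eta/\eta$. This gives
\[
\sup_t\int(\eta^sw)^2\dx+\int|D(\eta^sw)|^p\dy\le c\Big(\frac{2^i}\rr\Big)^s\int_{Q^i\cap\{w>0\}}(1+w^s)\dy\le c\Big(\frac{4^i}\rr\Big)^sY_i.
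\]
By \eqref{emb} and H\"older's inequality,
\[
Y_{i+1}\le c(4^i/\rr)^{s(1+p/n)}k^{-s(1-s/p_*)}Y_i^{1+\frac s{n+2}}.
\]
By fast geometric convergence \cite[Chapter I, Lemma 4.1]{d}, we get $Y_i\to0$ for $k=c\rr^{-\beta}(1+Y_0)^\beta$ with suitable $c$ and $\beta$. Hence $v\le k$ in $Q_{\rr/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}
Fix $Q_\rr\Subset\Omega_T$ with $\rr\le1$. The equation shows that $u$ is continuous in time with values in $L^2(B_\rr)$. By \eqref{conv} and dominated convergence,
\[
R_j:=\tilde a_j(\cdot,Du)-a(\cdot,Du)\to0\quad\text{in }L^{q'}(Q_\rr,\R^n).
\]
For large $j$, choose $\eps_j:=1/j+\|R_j\|_{L^{q'}(Q_\rr)}$. The theory of monotone operators \cite{li} provides $v_j\in C(L^2)\cap L^q(W^{1,q})$ with
\[
\partial_tv_j=\diver a_j(x,t,Dv_j)\ \text{ in }Q_\rr,\qquad v_j=u\ \text{ on }\partial_{par}Q_\rr.
\]
By the monotonicity of $\tilde a_j$ and Young's inequality,
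\begin{align*}
[a_j(\cdot,Dv_j)-a(\cdot,Du)]\cdot(Dv_j-Du)&\ge\big[\eps_j(1+|Dv_j|^2)^{\frac{q-2}2}Dv_j+R_j\big]\cdot(Dv_j-Du)\\
&\ge-c\eps_j\big(1+|Du|^q+|R_j/\eps_j|^{q'}\big).
\end{align*}
Testing the difference of the two equations with $v_j-u$, we conclude that $v_j\to u$ in $L^2(Q_\rr)$.

Lemma \ref{bdd} (i) gives $\rr+\osc_{Q_\rr}v_j\le cM$. We apply Proposition \ref{p1} to $v_j$ and let $j\to\infty$. By weak$^*$ lower semicontinuity, we obtain \eqref{est} and its variant for $\Gamma=0$. Since $d<\infty$, the smallness condition in this variant holds on all sufficiently small cylinders near any given point. Hence $Du\in L^\infty_\loc(\Omega_T,\R^n)$ in both cases.

Now let $d=\infty$, and let $\lambda\ge1$ bound $|Du|$ on $Q_\rr$. Choose $\chi\in C_c^\infty(B_{3\lambda},[0,1])$ with $\chi=1$ on $B_{2\lambda}$. Choose $g\in C^1([0,\infty))$ with $g=0$ on $[0,\lambda]$, $g'>0$ on $(\lambda,\infty)$, and $g'(s)=s^{p-2}$ for $s\ge2\lambda$. The derivative of $z\mapsto g(|z|)z/|z|$ is symmetric and non-negative, and its eigenvalues are comparable to $|z|^{p-2}$ for $|z|\ge2\lambda$. So, for large $N$, the field
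\[
\chi(z)a(x,t,z)+Ng(|z|)z/|z|
\]
satisfies the assumptions of Lemma \ref{std} in $Q_\rr$ with exponent $p$. It agrees with $a(\cdot)$ for $|z|\le\lambda$, so $u$ solves the corresponding equation. Thus $Du$ is locally H\"older continuous.\qed

\subsection{Proof of Theorem \ref{t2}}
\subsubsection*{Step 1: Existence}
Take $\eps_j:=1/j$. By \eqref{ggg} and \cite{li}, problem \eqref{pdd} with the field $a_j$ has a solution $u_j\in C([0,T];L^2(\Omega))\cap L^q(0,T;W^{1,q}(\Omega))$. Testing with $u_j-f$ and using \eqref{coer} with $\xi=Df$, we get for every $t\in(0,T)$
\begin{equation}\label{ener}
\begin{split}
&\|(u_j-f)(t)\|_{L^2(\Omega)}^2+\int_0^t\!\!\int_\Omega|Du_j|^p\dx\dd s\\
&\qquad\le c\int_0^t\Big(\int_\Omega(1+|Df|)^r\dx+\|\partial_tf\|_{W^{-1,p'}(\Omega)}^{p'}\Big)\dd s,
\end{split}
\end{equation}
with $c$ independent of $j$ and $t$. By \eqref{emb}, the sequence $\{u_j\}$ is bounded in $L^{p_*}_\loc(\Omega_T)$. By Lemma \ref{bdd}, it is bounded in $L^\infty_\loc(\Omega_T)$; here we use (i) if $f$ is bounded and (ii) otherwise. Proposition \ref{p1}, applied on small cylinders, then bounds $\{Du_j\}$ in $L^\infty_\loc$.

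The fluxes $a_j(\cdot,Du_j)$ are therefore locally bounded, uniformly in $j$. Comparing $u_j$ with its spatial mollification at a small scale $s$ and using the equation, we find locally
\[
|u_j(x,t_1)-u_j(x,t_2)|\le c\big(s+|t_1-t_2|/s\big).
\]
The choice $s=|t_1-t_2|^{1/2}$ gives a uniform $\frac12$-H\"older bound in time. So a subsequence converges locally uniformly to a function $u$ with the stated continuity properties.

Next, test the difference of the equations for $u_i$ and $u_j$ with $\eta(u_i-u_j)$, where $0\le\eta\in C_c^\infty(\Omega_T)$. By \eqref{conv} and the uniform bounds,
\[
\int\eta\,[a(\cdot,Du_i)-a(\cdot,Du_j)]\cdot(Du_i-Du_j)\dy\to0\qquad\text{as }i,j\to\infty.
\]
By $\eqref{str}_2$, $Du_j\to Du$ in $L^P_\loc$, so $u$ solves $\eqref{pdd}_1$. The lateral and initial conditions follow from \eqref{ener}, whose right-hand side tends to zero as $t\to0$.

\subsubsection*{Step 2: Higher differentiability}
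Let $\alpha=1$ and $0\le\eta\in C_c^\infty(\Omega_T)$. In this step, constants may depend on $\eta$, $\gamma$ and the local bounds for $Du$. For small $h\in\R^n$, set
\[
\mathcal D:=\mu^2+|Du|^2+|Du(\cdot+h)|^2,\qquad A:=a(\cdot,Du),\qquad E_h:=\int\eta^2\mathcal D^{\frac{p-2}2}|\tau_hDu|^2\dy.
\]
We test the equation for $\tau_hu$ with $\eta^2\tau_hu$. Using $\eqref{ref}_2$, \eqref{coef}, $\gamma\in L^2$ and $|\tau_hu|\le c|h|$, we get
\[
E_h\le c|h|E_h^{1/2}+c|h|^2+c\Big|\int\tau_hu\,\tau_hA\cdot D\eta^2\dy\Big|.
\]
We claim that the last term is also at most $c|h|E_h^{1/2}+c|h|^2$. If $p\ge2$, this follows from
\[
|\tau_hA|\le c|h|\big(\gamma+\gamma(\cdot+h)\big)+c\mathcal D^{\frac{p-2}2}|\tau_hDu|.
\]
If $p<2$, we write $\tau_hA=(h\cdot D)\int_0^1A(\cdot+sh)\dd s$, integrate by parts, and use that $A$ and $\mathcal D$ are bounded. Hence $E_h\le c|h|^2$. Since $E_h$ is comparable to $\int\eta^2|\tau_hV_{\mu,p}(Du)|^2\dy$, this proves (i).

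\subsubsection*{Step 3: The bound in terms of the energy}
Assume the hypotheses of (ii), and let $K$ stand for any quantity of the form of the right-hand side of \eqref{est2}. Since $q-1<p$, the equation shows that a smooth weighted mean of $u(\cdot,t)$ over $B_\rr$ varies by at most $K$ for $t\in(t_0-\rr^2,t_0)$. After subtracting a constant from $u$, Poincar\'e's inequality gives $\|u\|_{L^p(Q_\rr)}\le K$. For $\rr/2\le\tau\le\rr$, put
\[
Z(\tau):=\sup_{t_0-\tau^2<t<t_0}\int_{B_\tau}u^2\dx.
\]
By \eqref{emb}, $\|u\|_{L^{p_*}(Q_\tau)}\le KZ(\tau)^{1/(n+2)}$. Now test with $u$ times a cut-off function. Since $2$ and $p/(p+1-q)$ are smaller than $p_*$, H\"older's inequality gives
\[
Z(\tau_1)\le\frac c{(\tau_2-\tau_1)^2}\int_{Q_{\tau_2}}\big[1+(1+|Du|)^{q-1}|u|+u^2\big]\dy\le\frac{K\big(1+Z(\tau_2)^{\frac2{n+2}}\big)}{(\tau_2-\tau_1)^2}.
\]
Young's inequality and Lemma \ref{iter} (i) yield $Z(\rr/2)\le K$. Lemma \ref{bdd} (ii) then gives $|u|\le K$ in $Q_{\rr/4}$, and \eqref{est} gives $|Du|\le K$ in $Q_{\rr/8}$. A covering argument proves \eqref{est2}.\qed

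\section{Counterexamples}\label{cex}

We translate time so that the singularity is at the origin. Condition \eqref{coef} will be checked on each time slice by means of the following lemma.

\begin{lemma}\label{haj}
Let $m$ and $\omega$ be positive functions on a ball. Suppose that $m$ is $1$-Lipschitz, and that $\omega(x')\le c\,\omega(x)$ whenever $|x'-x|\le m(x)/2$. If $F\in C^1$ satisfies $|F|+m|DF|\le\omega$, then
\[
|F(x_1)-F(x_2)|\le|x_1-x_2|^\alpha[\gamma(x_1)+\gamma(x_2)]\qquad\text{with }\gamma:=c\,\omega m^{-\alpha}.
\]
For $\alpha=1$ we also have $|DF|\le\gamma$.
\end{lemma}

\begin{proof}
If $|x_1-x_2|\le m(x_i)/2$ for some $i$, the mean value theorem bounds the left-hand side by $c|x_1-x_2|\omega(x_i)/m(x_i)$, which suffices. Otherwise $|F(x_i)|\le(2|x_1-x_2|/m(x_i))^\alpha\omega(x_i)$ for both $i$.
\end{proof}

\subsection{The case $\alpha d\le n+2$}\label{ex1}
We adapt the familiar $\log\log$ example. On $B_{1/10}\times(-\frac1{100},\frac1{100})$ put
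\[
s:=|x|^2+|t|,\qquad\Lambda(s):=\log\log\frac1s\ge1,\qquad u:=x_1\Lambda(s).
\]
Then $u$ is bounded. Its gradient $Du=\Lambda e_1+2x_1\Lambda'x$ lies in $L^q$ and is unbounded near the origin. Let $E(z):=(1+|z|^2)^{(p-2)/2}z$, and write $E(\tau e_1)=g(\tau)e_1$. The field $X:=x_2(-x_2,x_1,0,\dots,0)$ satisfies $X\cdot x=0$ and $\diver X=x_1$. For $t\ne0$ define
\[
F:=E(\Lambda e_1)-E(Du)+\big[\sign t-2g'(\Lambda)\big]\Lambda'X,\qquad a(x,t,z):=E(z)+F(x,t),
\]
and set $F(\cdot,0):=0$. Then
\[
\diver a(x,t,Du)=2x_1g'(\Lambda)\Lambda'+\big[\sign t-2g'(\Lambda)\big]\Lambda'x_1=\partial_tu.
\]
As $u$ is continuous across $t=0$, it is a weak solution.

The $k$-th derivative of $\Lambda$ is $O(s^{-k}/\log\frac1s)$ for $k=1,2$. With $m:=\sqrt s$, we therefore have
\[
|F|+m|DF|\le c\Lambda^p\big(\log\tfrac1s\big)^{-1}\le c\big(\log\tfrac1s\big)^{-1/2}.
\]
So \eqref{ref} holds with $\mu=1$, for any $q\ge p$. By Lemma \ref{haj}, \eqref{coef} holds with $\gamma=cs^{-\alpha/2}(\log\frac1s)^{-1/2}$. This function belongs to $L^d$ if $\alpha d<n+2$. It does so also if $\alpha d=n+2$, because then $d>2$. This proves Theorem \ref{t3} (i) in the present case.

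\subsection{The case $\Gamma<0$}\label{ex2}
Here the gradient blows up in a self-similar way. We first construct the profile.

\begin{lemma}\label{prof}
For every $\beta\in(0,1)$ there are $s_0>0$, $U\in C^1([0,\infty))\cap C^\infty((0,\infty))$ and $K\in C^\infty([0,\infty))$ such that $U'(0)=0$, $U'>0$ on $(0,\infty)$, and
\begin{equation}\label{ode}
s^{1-n}\big(s^{n-1}K(U')^{p-1}\big)'=sU'-\beta U.
\end{equation}
Moreover $1\le K\le c$, $K=1$ on $[0,s_0]$, and $s|K'|+s^{2-\beta}|U''|\le c$ on $[s_0,\infty)$. Finally, $s^{1-\beta}U'$ has a finite positive limit as $s\to\infty$.
\end{lemma}

\begin{proof}
We work with $\Phi:=K(U')^{p-1}$, $g:=sU'-\beta U$ and $J:=s^{1-\beta}U'$, and normalize $U(0)=-1/\beta$. Equation \eqref{ode} then becomes
\begin{equation}\label{sys}
\Phi(s)=s\int_0^1\tau^{n-1}g(\tau s)\dd\tau,\qquad J'=s^{-\beta}g',\qquad g(0)=1.
\end{equation}
We first solve it near zero with $K=1$. We then extend $(\Phi,g,J)$, preserving \eqref{sys}, and recover $U$ and $K$ from $J$ and $\Phi$.

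\emph{Near the origin.} Write $U'=s^{1/(p-1)}v$, so that $g=1+sU'-\beta\int_0^sU'$. With $K=1$, we must solve
\[
v(s)=\Big(\int_0^1\tau^{n-1}g(\tau s)\dd\tau\Big)^{\frac1{p-1}}.
\]
The function $g-1$ is linear in $v$ and bounded by $cs^{p'}\|v\|_\infty$. So, for small $s_0$, the right-hand side is a contraction on a small closed ball around the constant $n^{-1/(p-1)}$ in $C([0,2s_0])$. We denote the resulting solution by $U_0,\Phi_0,g_0,J_0$; it is smooth for $s>0$. Since $\Phi_0'\to1/n$ as $s\to0$, after decreasing $s_0$ we have $U_0''>0$ on $(0,2s_0]$. Hence $g_0'=sU_0''+(1-\beta)U_0'>0$ there.

\emph{Intermediate range.} Let $0<\eps<s_0$. Take a smooth $\chi$ with values in $[0,1]$, equal to $1$ on $[0,s_0]$ and to $0$ on $[s_0+\eps,\infty)$. Define $U_1,\Phi_1,g_1,J_1$ by \eqref{sys} and $g_1'=\chi g_0'$, with $U_1=U_0$ on $[0,s_0]$.

On $[s_0,s_0+\eps]$ the function $\Delta:=J_0-J_1$ is non-negative and non-decreasing. With $c$ independent of $\eps$, we have there
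\[
g_0-g_1\le c\Delta,\qquad\Phi_0-\Phi_1\le c\eps\Delta,\qquad(U_0')^{p-1}-(U_1')^{p-1}\ge\Delta/c.
\]
Fixing $\eps$ small, we get $\Phi_1\ge(U_1')^{p-1}$ on this interval. For $s\ge s_0+\eps$, the functions $g_1$ and $J_1$ are positive constants $\bar g$ and $\bar J$, so $U_1'$ decreases. On the other hand $\Phi_1$ increases, because $g_1$ is positive and non-decreasing. Thus $\Phi_1\ge(U_1')^{p-1}$ everywhere. Also, $\Phi_1=\bar gs/n-Cs^{1-n}$ for $s\ge s_0+\eps$, with a constant $C$.

\emph{Near infinity.} Let $\vartheta:=(1-\beta)(p-1)$. Take a smooth $\theta>0$ with $\theta=1$ on $[0,1]$ and $\theta(s)=s^{-1-\vartheta}$ for $s\ge2$. For large $S$, set
\[
\Phi(s):=\Phi_1(s)\theta(s/S),\qquad g:=\Phi'+(n-1)\Phi/s.
\]
Define $J$ by \eqref{sys}, with $J=J_1$ on $(0,S]$. For $s\ge S$, and with $c$ independent of $S$,
\[
c^{-1}S^{1+\vartheta}s^{-\vartheta}\le\Phi,\qquad\Phi+s|\Phi'|+s^2|\Phi''|\le cS^{1+\vartheta}s^{-\vartheta}.
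\]
Hence $|J'|\le cS^{1+\vartheta}s^{-2-\vartheta-\beta}$ and $\int_S^\infty|J'|\dd s\le cS^{-\beta}$. For $S$ large, $J$ therefore converges at infinity and stays in $[\bar J/2,2\bar J]$ on $[S,\infty)$. On the same half-line, $K=\Phi s^\vartheta J^{1-p}$ is comparable to $S^{1+\vartheta}$, so $K\ge1$ for $S$ large. With $S$ now fixed, the bounds on $K'$ and $U''$ follow from those on $\Phi'$ and $J'$.
\end{proof}

Put $\sigma:=2+(1-\beta)(p-2)>1$. Since $\Gamma<0$, we can choose $\beta\in(0,1)$ with
\begin{equation}\label{beta}
(1-\beta)(q-p)>\alpha-\frac{n+\sigma}d,\qquad(1-\beta)q<n+\sigma.
\end{equation}
Indeed, the second inequality is equivalent to $(1-\beta)(q-p+2)<n+2$. If $q-p\le n$, any small $\beta$ works. Otherwise we take $1-\beta=2/(q-p)$.

On $B_1\times(-1,0)$ define $\rho(t):=(-\sigma t)^{1/\sigma}$, $m:=|x|+\rho$, and
\[
u(x,t):=\rho^\beta U(|x|/\rho),\qquad b(x,t):=\big[K(|x|/\rho)-1\big]|Du|^{p-q},
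\]
with $b:=0$ where $|x|\le s_0\rho$. The flux in \eqref{dp} then equals $K(|x|/\rho)|Du|^{p-2}Du$. We have
\[
\partial_tu=\rho^{\beta-\sigma}(sU'-\beta U)\big|_{s=|x|/\rho},\qquad\beta-\sigma=(\beta-1)(p-1)-1.
\]
So \eqref{ode} shows that $u$ solves \eqref{dp} for $t<0$. By Lemma \ref{prof} and \eqref{ode}, $b\ge0$ and
\begin{equation}\label{bounds}
|u|+m|Du|+m^\sigma|\partial_tu|\le cm^\beta,\qquad b+m|Db|\le cm^{(1-\beta)(q-p)}.
\end{equation}
Thus \eqref{ref} holds with $\mu=0$. By Lemma \ref{haj}, \eqref{coef} holds with $\gamma=cm^{(1-\beta)(q-p)-\alpha}$. Since $|\{m<s\}|\le cs^{n+\sigma}$, conditions \eqref{beta} give $\gamma\in L^d$ and $Du\in L^q$. On the other hand,
\[
|Du|=U'(1)\rho^{\beta-1}\to\infty\qquad\text{on }|x|=\rho(t),\text{ as }t\uparrow0.
\]

It remains to continue the solution past $t=0$. As $t\uparrow0$, $u(\cdot,t)$ converges uniformly to $C|x|^\beta$ for some $C>0$. For $0\le t<1$ put $b:=1$ and $\gamma:=0$, and solve \eqref{dp} with initial value $C|x|^\beta$ and lateral value $C$. By \cite{li} and Lemma \ref{bdd} (i), whose proof does not use $q<p+1$, this solution is bounded and its gradient lies in $L^q$. The two pieces form a weak solution in $B_1\times(-1,1)$. This completes the proof of Theorem \ref{t3} (i).

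\subsection{Proof of Theorem \ref{t3} (ii)}
Let $u$ be either of the two solutions above. Let $0\le\zeta\le1$ be smooth, compactly supported in the corresponding cylinder, and equal to one near the origin. The function $(1-\zeta)u$ is Lipschitz continuous for $t<0$; in the second example this follows from \eqref{bounds}. Let $f$ be a bounded Lipschitz extension of it to $\R^{n+1}$.

In the case of Section \ref{ex1}, we keep the same field. In the case of Section \ref{ex2}, we take $a(x,t,z):=|z|^{p-2}z$ for $t\ge0$, and
\[
a(x,t,z):=\big[\zeta+(1-\zeta)K(|x|/\rho)\big]|z|^{p-2}z+\zeta b|z|^{q-2}z\qquad\text{for }t<0.
\]
The coefficient in brackets lies in $[1,c]$ and is Lipschitz in $x$, uniformly in $t$. The coefficient $\zeta b$ obeys the same bounds as $b$ in \eqref{bounds}. So the structure conditions persist, and $u$ is still a solution for $t<0$.

In both cases, $|a(x,t,z)|\le c(1+|z|)^{p-1}$ outside the support of $\zeta$. Suppose that $v$ is a weak solution of \eqref{pdd} with locally bounded gradient. Then, up to any time $t_1<0$, both $a(\cdot,Dv)$ and $a(\cdot,Du)$ belong to $L^{p'}$, while $v-u$ has zero lateral and initial values. Testing the difference of the equations with truncations of $v-u$ and using monotonicity, we get $v=u$ for $t<0$. This is a contradiction, because $Du$ is unbounded as $(x,t)\to(0,0)$ with $t<0$.\qed

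\end{document}
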